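\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\ov}{\overline}
\newcommand{\TV}{{\rm TV}}

\begin{document}
\title{Products of Random Channels and Classical Sampling\\ of Noisy Circuits with All-to-All Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ be the output distribution of $L$ layers of Haar random two-qubit gates on $n$ qubits, each layer placed on an independent random perfect matching. Between layers, every qubit suffers noise of rate $\gamma>0$. The noise may be non-unital, provided that it displaces the maximally mixed state by less than an absolute constant. We split $p$ into a decaying part, which is exponentially small in $\gamma n$, and a fluctuating part, which we compute through a least squares problem of polynomial size.

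It follows that a classical algorithm samples $p$ within mean total variation distance $\varepsilon$ in time $(n/\varepsilon)^C$, for almost all choices of the matchings, as soon as $L\ge C\log(2/\gamma)$ and $\gamma n\ge C\log(n/\varepsilon)$. The constant $C$ does not depend on the noise. The result covers weak amplitude damping and circuits of constant depth. It uses neither anticoncentration nor geometric locality.
\end{abstract}

\section{Introduction}

This paper is about noisy random quantum circuits in which any qubit may be paired with any other, as in recent trapped-ion experiments \cite{DeC}. Such a circuit is a product of independent, identically distributed random channels. In the Heisenberg picture the factors are contractions, and they all fix the identity matrix. Bruneau, Joye and Merkli \cite{BJM} showed that a random product with these two features splits into a decaying and a fluctuating process. We carry out a similar splitting separately on each wire of the circuit, and use it to decide whether the output can be sampled classically. For non-unital noise this question was raised in \cite{FGGKS,Mele}, and the all-to-all case is singled out in \cite{Lee} as lying outside the reach of their method. Theorems \ref{t1} and \ref{t2} treat the two parts. Together they give the sampler of Theorem \ref{t3}.

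\subsection{General results}

Let $n$ be even. In each of $L$ layers, the $n$ qubits are paired by a uniformly random perfect matching, and a Haar distributed gate $U\in U(4)$ acts on each pair. All choices are independent. The sequence of matchings is called the {\it architecture}. Between consecutive layers, every qubit passes through a channel $\cN$. The input is $|0^n\rangle$, and $p$ is the law of a final measurement in the computational basis. In Bloch coordinates, write
$$
\cN\big(\tfrac12(1+r\cdot\sigma)\big)=\tfrac12\big(1+(a+Br)\cdot\sigma\big),\qquad
t=|a|,\quad u=\tfrac13\Tr B^TB,\quad \gamma=1-u .
$$
The channel is unital when $t=0$, and unitary when $\gamma=0$. We always assume $\gamma>0$.

A {\it wire} is an output leg of a gate. On every wire we split the $2\times2$ matrices into multiples of the identity and traceless matrices. This gives an expansion
\begin{equation}\label{split}
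2^np(0^n)=\sum_Hf_H,
\end{equation}
where $H$ is the set of wires on which the traceless part is taken (see Section \ref{s:dec}). A gate is {\it active} if one of its two wires is in $H$. We write $S(H)$ for the set of active gates.

\begin{thm}[Decaying part]\label{t1}
For every $\theta\in(0,1)$ there are $t_0,C>0$ with the following property. If $t\le t_0$, $L\ge C\log(2/\gamma)$ and $\gamma n\ge C\log n$, then, averaging over the architecture and the gates,
$$
\E\sum_{H:\,|S(H)|\ge\theta n}f_H^2\le e^{-\theta\gamma n/12}.
$$
\end{thm}

\noindent{\it Remark.} 1. The remaining terms cannot be handled by a further truncation of the same kind. At constant depth, or under non-unital noise, the second moment of \eqref{split} is not bounded in $n$ \cite{DHB,FGGKS}. We shall therefore approximate ratios of probabilities.

\medskip
Number the gates of the last layer $1,\dots,n/2$. Let $x_i\in\{0,1\}^2$ be the outcome at the $i$-th of them, and put $x_{<i}=(x_1,\dots,x_{i-1})$. Running times count arithmetic operations on real numbers.

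\begin{thm}[Fluctuating part]\label{t2}
Fix an integer $b\ge1$. There are $t_0,C>0$, depending only on $b$, with the following property. Let $0<\varepsilon<1$ and
\begin{equation}\label{hyp}
t\le t_0,\qquad L\ge C\log(2/\gamma),\qquad \gamma n\ge C\log(n/\varepsilon).
\end{equation}
Given the circuit and $x_{<i}$, one can compute in time $(n/\varepsilon)^C$ a distribution $q_i(\cdot\,|x_{<i})$ such that, for all architectures outside a set of probability $n^{-b}$, and all $i$,
$$
\E\sum_{x_{<i}}p(x_{<i})\,\big\|p(\cdot\,|x_{<i})-q_i(\cdot\,|x_{<i})\big\|_\TV\le\varepsilon/n .
$$
Here the expectation is over the gates.
\end{thm}

Drawing the outcomes one pair at a time leads to our main result.

\begin{thm}[Sampling]\label{t3}
Under \eqref{hyp}, a classical algorithm with running time $(n/\varepsilon)^{C+1}$ samples from a distribution $q$ such that $\E\|p-q\|_\TV\le\varepsilon$, for all architectures outside a set of probability $n^{-b}$. The same holds if the noise also acts after the last layer.
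\end{thm}

\noindent{\it Remarks.} 2. For a fixed channel the depth threshold is a constant, and there is no upper bound on $L$. The algorithm reads only the last $O(\log(n/\varepsilon))$ layers.

3. The exponent does not depend on $\gamma$. At logarithmic depth and inverse polynomial error, the noise rate may be as small as a constant times $(\log n)/n$.

4. We do not treat $t>t_0$, nor depths below $C\log(2/\gamma)$. The constants are far too large to say anything about existing experiments.

\subsection{Circuits and products of random matrices}

In \cite{BJM} each factor is written as $M=P+M_Q$, with $P$ a rank one projection onto the common invariant vector. A product of the $M_Q$ decays exponentially even though a single factor need not contract. The reason is that good blocks recur, while the stretches between them cost only a bounded factor. What is left is a rank one operator that keeps fluctuating.

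Applied to a whole layer, this argument gives constants that depend on the dimension $4^n$. In the expansion \eqref{split}, the analogues of the products of the $M_Q$ are connected networks of traceless wires. A similar balance between good steps and bounded losses appears twice below. Proposition \ref{p:weights} shows that networks of moderate size are summable, because gates that carry a single traceless wire contract and the other gates are paid for by the ends of the network. Proposition \ref{p:ratio} shows that deleting a connected set of gates changes the probability of an outcome very little, apart from a few exceptional gates of bounded cost.

The usual route from summable weights to an algorithm is a power series for $\log p$. Here the weights are small only in the mean, and regions where they are large have positive density. On a lattice one could surround such regions by buffers, but in our graph a ball of radius $O(\log n)$ already contains all the qubits. We replace the series by a least squares problem, whose error is controlled by the true ratios alone (Proposition \ref{p:ls}).

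\subsection{Related works}

\qquad{\it Noisy circuit sampling.} Aharonov, Gao, Landau, Liu and Vazirani \cite{AGLLV}, building on \cite{GD}, sample random circuits with depolarizing noise in time $(n/\varepsilon)^{O(1/\gamma)}$. They assume anticoncentration, which requires depth of order $\log n$ \cite{DHB}. Fefferman et al.\ \cite{FGGKS} proved that anticoncentration fails at every depth under amplitude damping, and left the complexity of sampling open. Mele et al.\ \cite{Mele} simulate expectation values under arbitrary local noise, and again list sampling as open. A result for all circuits is not to be expected, since non-unital noise can supply fresh qubits for error correction \cite{BGH}.

The later samplers known to us are geometrically local. Those of \cite{Lee,ZLJG} rest on an approximate Markov property of the output. Nelson et al.\ \cite{NRYZG} obtain polynomial time for arbitrary geometrically local circuits of unital operations with depolarizing noise, beyond depth $\Theta(\gamma^{-1}\log\gamma^{-1})$. Pu et al.\ \cite{Pu} treat non-unital noise under a strong reset condition, and one-dimensional random circuits with amplitude damping of strength at least $0.60$. To our knowledge, Theorem \ref{t3} is the first efficient sampler for all-to-all random circuits with weak non-unital noise. Below logarithmic depth it appears to be new even for depolarizing noise.

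{\it Methods.} We use the expansion in Pauli paths \cite{GD,AGLLV}, the Markov process for second moments of \cite{DHB,DHB2}, and the standard tree bound for polymer models \cite{KP}. The exploration in Section \ref{s:ls} is a form of disagreement percolation \cite{BM}. The idea of certifying a ratio by a convex program built on such an exploration is due to Moitra \cite{Mo}, in the context of the Lov\'asz local lemma. Our treatment of small denominators by fractional moments follows Aizenman and Molchanov \cite{AM}.

\subsection{Organization of this paper}

Section \ref{s:det} contains the algebraic part of the argument and the algorithm. Theorems \ref{t1} and \ref{t2} are proved in Section \ref{s:proofs}, and Theorem \ref{t3} in Section \ref{s:sample}. Section \ref{s:ex} specializes the result to amplitude damping combined with depolarizing noise.

\section{Deterministic results}\label{s:det}

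In this section the architecture is fixed. We write $\E_I$ for Haar integration over the gates in a set $I$, and $\|\cdot\|$ for the $L^2$ norm over all gates. The gates are the vertices of a multigraph of degree at most four, whose edges are the wires of the layers $1,\dots,L-1$. The wires of the last layer are called {\it final}. A connected set of gates is determined by a breadth-first search that records a subset of the four legs of each gate. Hence at most $16^m$ connected sets of size $m$ contain a given gate.

\subsection{Decomposition of the circuit}\label{s:dec}

Fix $i$. Let $g_0$ be the $i$-th gate of the last layer, and put $F=4^ip(x_1=\dots=x_i=00)$. Label each wire by a Pauli matrix. The final wires of the first $i$ gates get $1$ or $Z$, and the other final wires get $1$. A gate $U$ with incoming label $R$ and outgoing label $Q$ has amplitude
$$
\tfrac14\Tr\big(Q\,U\cN^{\otimes2}(R)U^*\big),\qquad\text{or}\quad\langle00|U^*QU|00\rangle\quad\text{in the first layer.}
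$$
Then $F$ is the sum over all labelings of the product of the amplitudes. Let $f_H$ be the sum over the labelings that differ from $1$ exactly on $H$. For $i=n/2$ this is \eqref{split}. For smaller $i$, each $f_H$ is either the same or zero.

If $Q=1$, the amplitude is $1$ for $R=1$ and $0$ otherwise. So we may restrict to {\it histories}, meaning sets $H$ in which every non-final wire ends at an active gate. The term $f_H$ depends only on the gates in $S(H)$, and integrating over any one of them gives zero.

Near the input and the output we group histories together. Let $d$ be an absolute constant, chosen in Proposition \ref{p:weights}. Put $D=2^d$ and assume $L>2d$. The first $d$ layers form the {\it bottom zone}, the last $d$ layers the {\it top zone}, and the others the {\it middle zone}. The {\it closure} $\ov g$ of a gate is $g$ with all its descendants in the top zone, $g$ with all its ancestors in the bottom zone, and $\{g\}$ in the middle zone. Set
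$$
\ov H=\bigcup_{g\in S(H)}\ov g,\qquad T^+=\{g:\ov g\cap T\ne\emptyset\}.
$$
Then $|\ov H|\le D|S(H)|$ and $|T^+|\le D|T|$. For a set $T$ of gates, define
\begin{equation}\label{ZT}
Z_T=\E_{T^+}F=\sum_{H:\,\ov H\cap T=\emptyset}f_H .
\end{equation}
Thus $Z_\emptyset=F$. Each $Z_T$ is nonnegative, has mean one, and does not depend on the gates in $T^+\supset T$. Being real analytic, it is positive almost everywhere.

Link two active gates if a wire of $H$ joins them or if their closures meet. Call a nonempty history {\it connected} if these links connect $S(H)$. The closure of a connected history is called a {\it polymer}. It is a connected set of gates and meets the last layer. The {\it weight} $w(P)$ of a polymer is the sum of $f_H$ over connected histories with $\ov H=P$. It depends only on the gates in $P$, and can be computed in time $e^{O(|P|)}$.

Every history is, in a unique way, a union of connected histories with disjoint closures, and $f_H$ factorizes accordingly. So $Z_T$ is the sum of $w(\cP)=\prod_{P\in\cP}w(P)$ over all families $\cP$ of disjoint polymers that avoid $T$. In particular, for $j\notin T$,
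\begin{equation}\label{rec}
Z_T=Z_{T\cup\{j\}}+\sum_{P\ni j,\ P\cap T=\emptyset}w(P)\,Z_{T\cup P}.
\end{equation}

\subsection{Uniform bounds}

\begin{lem}\label{l:unif}
\begin{enumerate}
\item If $T\subset T'$, then $Z_T\le16^{D|T'\setminus T|}Z_{T'}$.
\item If $w$ is a product of weights of disjoint polymers and $I$ is a set of gates, then $|w|\le16^{|I|}(\E_Iw^2)^{1/2}$.
\item We have $t\le3\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
1. Expand the noise in Kraus operators. As a function of one gate $U$, the probability $F$ has the form
\begin{equation}\label{form}
\sum_l|\Tr A_lU|^2,
\end{equation}
and so do its partial averages. The mean of \eqref{form} is $\frac14\sum_l\|A_l\|_{\rm HS}^2$, and its maximum is at most $4\sum_l\|A_l\|_{\rm HS}^2$. Apply this to the gates of $T'^+\setminus T^+$ in turn.

2. In each gate, $w$ lies in the span of the functions $U_{ab}\ov U_{cd}$. This space is translation invariant and has dimension at most $256$. On a translation invariant space of dimension $N$ over a compact group, the supremum norm is at most $\sqrt N$ times the $L^2$ norm.

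3. The map $r\mapsto a+Br$ sends the unit ball into itself. So the singular values of $B$ are at most one, and the smallest one, $\sigma$, satisfies $\sigma^2\ge3u-2$. The image contains the ball of radius $\sigma$ about $a$. Hence $t\le1-\sigma\le1-\sigma^2\le3\gamma$.
\end{proof}

\subsection{A least squares problem}\label{s:ls}

Put $\rho(T)=Z_T/Z_{\{g_0\}}$. Our aim is to compute $\rho(\emptyset)$. Fix integers $k,k'\ge1$ and a number $\beta>0$. For a real function $v$ on sets of gates, define the residual
$$
e_v(T,j)=v(T)-v(T\cup\{j\})-\sum_{P\ni j,\ P\cap T=\emptyset,\ |P|\le k'}w(P)\,v(T\cup P).
$$

We build a finite rooted tree. Each node $\nu$ carries two sets $T_1,T_2$ and a coefficient $w_\nu$. The root carries $(\emptyset,\{g_0\})$ and the coefficient $1$. A node is {\it closed} if $T_1=T_2$, and {\it terminal} if $T_1\ne T_2$ and $|T_1\cup T_2|>k$. These nodes have no children. All other nodes are {\it internal}.

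At an internal node, let $j$ be the first gate of $T_1\triangle T_2$ in a fixed order. Let $T_a$ be the set that does not contain $j$, and $T_{a'}$ the other one. In one child, $T_a$ is replaced by $T_a\cup\{j\}$. For each polymer $P$ in the sum defining $e_v(T_a,j)$ there is one more child, in which $T_a$ is replaced by $T_a\cup P$ and the coefficient is multiplied by $w(P)$.

At every node, $T_1\cup T_2$ is connected, contains $g_0$, and has at most $k+k'$ elements. Also $w_\nu=w_1w_2$, where $w_1$ and $w_2$ are products of weights of disjoint polymers contained in $T_1$ and $T_2$ respectively. Each step increases $|T_1|+|T_2|$, and at most $16^m+1$ children increase it by $m$. So there are $e^{O(k)}$ internal nodes and $e^{O(k+k')}$ nodes in all. Define the quadratic form
\begin{equation}\label{Q}
\cQ(v)=\sum_{\rm terminal}|w_\nu|\big(v(T_1)^2+v(T_2)^2\big)
+\sum_{\rm internal}|w_\nu|\big(\beta\,e_v(T_a,j)^2+\beta^{-1}v(T_{a'})^2\big).
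\end{equation}

\begin{prop}\label{p:ls}
Let $v$ minimize $\cQ$ subject to $v(\{g_0\})=1$. Such a $v$ can be found in time $e^{O(k+k')}$, and
$$
|v(\emptyset)-\rho(\emptyset)|\le\cQ(\rho).
$$
\end{prop}

\begin{proof}
A minimizer solves a linear system in the values of $v$ on the sets that occur in the tree. Put $W_\nu=\rho(T_1)v(T_2)-\rho(T_2)v(T_1)$. This equals $\rho(\emptyset)-v(\emptyset)$ at the root, and vanishes at closed nodes. At an internal node, expand $\rho(T_a)$ and $v(T_a)$ by the definition of the residual. This gives
$$
w_\nu W_\nu=\sum_{\text{children }\nu'}w_{\nu'}W_{\nu'}\pm w_\nu\big(e_\rho(T_a,j)\,v(T_{a'})-\rho(T_{a'})\,e_v(T_a,j)\big).
$$
Sum over the internal nodes and apply the Cauchy--Schwarz inequality, to get $|\rho(\emptyset)-v(\emptyset)|\le\sqrt{\cQ(\rho)\cQ(v)}$. Since $\rho(\{g_0\})=1$, we have $\cQ(v)\le\cQ(\rho)$.
\end{proof}

\section{Proofs of Theorems \ref{t1} and \ref{t2}}\label{s:proofs}

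\subsection{The probabilistic setting}

We fix the exponents
$$
s=0.87,\qquad\alpha=2s-1=0.74,\qquad\alpha'=0.745 .
$$
What matters is that $2\cdot5^{-s/2}<1$ and $\alpha<\alpha'<3/4$.

For an active gate $g$, let $\pi(g)=1/5$ if exactly one of its wires is in $H$, and $\pi(g)=3/5$ if both are. Let $c(g)=3$ in the first layer. In the other layers, let $c(g)$ be
\begin{equation}\label{ci}
c_0=(1+t^2)^2-1,\qquad c_1=u(1+t^2),\qquad c_2=u^2,
\end{equation}
according to the number of wires of $H$ that end at $g$. Note that $c_0\le3t^2$ and $c_1,c_2\le1+t^2$. Define
$$
\omega(H)=3^{-\#\{\text{final wires in }H\}}\prod_{g\in S(H)}c(g)\pi(g).
$$

\begin{lem}\label{l:second}
The $f_H$ are orthogonal and $\|f_H\|^2\le\omega(H)$, with equality if $i=n/2$.
\end{lem}

\begin{proof}
Multiply each gate on the left by an independent uniform Pauli matrix. This preserves the Haar measure and multiplies distinct labelings by distinct characters. So the contributions of distinct labelings are orthogonal. For $Q\ne1$, the mean square amplitude is $1/5$ in the first layer. In the other layers it is
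$$
\frac1{15}\sum_{R'\ne1}\Big(\frac14\Tr R'\cN^{\otimes2}(R)\Big)^2,
$$
which does not depend on $Q$. Summing over outgoing labels produces $\pi(g)$, and averaging over incoming labels produces \eqref{ci}. On a final wire only one of the three labels is allowed.
\end{proof}

\begin{lem}\label{l:neg}
There is an absolute constant $C_0\ge1$ such that, for $T\subset T'$ and $I=T'^+\setminus T^+$,
$$
\E_I\,(Z_T/Z_{T'})^{-\alpha'}\le C_0^{|I|}.
$$
The same bound holds with $\alpha$ in place of $\alpha'$.
\end{lem}

\begin{proof}
By integrating out one gate at a time, it suffices to consider a form \eqref{form} of mean one. By convexity we may take it to be $|X|^2$, with $X=\Tr AU$ and $\|A\|_{\rm HS}=2$. By invariance we may take $A$ diagonal, with entries $a_1\ge\dots\ge a_4\ge0$. Then $a_1\ge1$.

Replace $U$ by $(V\oplus1)U$, with $V$ uniform on $SU(2)=S^3$. Given $U$, the variable ${\rm Re}\,X$ is an affine function of $V$ whose gradient has length at least $|a_1U_{11}+a_2\ov U_{22}|$. The Fourier transform of the uniform measure on $S^3$ is $O(|\xi|^{-3/2})$. Therefore
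$$
|\E e^{{\rm i}\xi\,{\rm Re}X}|\le C|\xi|^{-3/2}\,\E|a_1U_{11}+a_2\ov U_{22}|^{-3/2}\le C'|\xi|^{-3/2}.
$$
The last step uses that the upper left $2\times2$ block of a Haar matrix in $U(4)$ is uniformly distributed on the set of contractions \cite{Col}.

The law of $X$ is rotation invariant. With $G$ a standard Gaussian vector in ${\mathbb R}^2={\mathbb C}$, we obtain
$$
\P(|X|\le r)\le e^{1/2}\,\E e^{-|X|^2/2r^2}=e^{1/2}\,\E e^{{\rm i}\langle G,X\rangle/r}\le C''r^{3/2}.
$$
Since $2\alpha'<3/2$, this bounds $\E|X|^{-2\alpha'}$. The case of $\alpha$ follows from Jensen's inequality.
\end{proof}

For a connected set $\Lambda$ of gates, let $\cyc(\Lambda)$ be the number of wires with both ends in $\Lambda$, minus $|\Lambda|-1$. Put $r_0=b+2$. We call an architecture {\it $(\eta,K)$-sparse} if
$$
\cyc(\Lambda)\le\eta|\Lambda|+r_0
$$
for every connected set $\Lambda$ of at most $K$ gates that meets the last layer.

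\begin{lem}\label{l:sparse}
For every $\eta>0$ there is $\theta>0$ such that, for $n$ large and all $L$, the architecture is $(\eta,\theta n)$-sparse with probability at least $1-n^{-b}/2$.
\end{lem}

\begin{proof}
We may assume that the outputs of each layer are joined to the inputs of the next by an independent uniform bijection. A violating set of size $m\le n/4$ contains a spanning tree rooted in the last layer, and $l=\lfloor\eta m\rfloor+r_0+1$ further wires. The root and the search record of the tree can be chosen in at most $n16^m$ ways. Once the tree is exposed, the further wires can be prescribed in at most $\binom{4m^2}{l}$ ways, and each choice occurs with probability at most $(2/n)^l$. So the probability of a violation of size $m$ is at most $n16^m(8em/\eta n)^l$. If $m\le\theta n$ and $\theta$ is small, this is at most $n2^{-m}(8em/\eta n)^{r_0}$. The sum over $m$ is $O(n^{-b-1})$.
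\end{proof}

\subsection{Proof of Theorem \ref{t1}}

Let $\omega'$ be obtained from $\omega$ by replacing $t^2$ by $2t^2$ and $u$ by $u'=1-\gamma/2$ in \eqref{ci}. Every active gate outside the first layer gains a factor of at least $e^{\gamma/2}$. These gates make up at least a third of $S(H)$, so
\begin{equation}\label{tilt}
\omega'(H)\ge e^{\gamma|S(H)|/6}\,\omega(H).
\end{equation}
It suffices to show that $\E\sum_H\omega'(H)\le e^{\theta\gamma n/12}$.

Put $a'=2t^2/3$. For $t\le1/12$, Lemma \ref{l:unif} gives $3a'+u'\le1$. We define random sets $X_j$ of occupied wires in layer $j$. In the first layer, each gate has both wires occupied with probability $1/5$, and otherwise neither. Each later layer consists of two steps.
\begin{itemize}
\item[-] {\it Noise.} Each wire independently becomes occupied with probability $a'$, keeps its state with probability $u'$, and otherwise becomes vacant.
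\item[-] {\it Gates.} If the two inputs of a gate agree, its outputs copy them. Otherwise both outputs are occupied with probability $1/5$, and both are vacant with probability $4/5$.
\end{itemize}
Consider the histories of the first $j$ layers whose set of wires in layer $j$ is $A$. We claim that the sum of $\prod c(g)\pi(g)$ over them, with the modified values of $c$, is $3^{|A|}\P(A\subset X_j)$. This is clear for $j=1$. The noise step preserves this form, since it gives weight $u'$ to a wire that stays in the set and $3a'$ to a wire that joins it. At a gate, the sum of $3^{|A'|}$ over nonempty sets $A'$ of occupied inputs is $0$, $3$ or $15$. This is $15$ times the probability that the outputs are occupied, and $15\pi(g)$ is $3$ or $9$ as required. The claim follows, and gives
$$
\sum_H\omega'(H)=\sum_A\P(A\subset X_L)=\E\,2^{|X_L|}.
$$

Let $1\le\zeta\le4$. A noise step starting from $m$ occupied wires turns $\zeta^m$, in expectation, into
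\begin{equation}\label{noise}
\big(1+a'(\zeta-1)\big)^n\,\tilde\zeta^{\,m},\qquad\tilde\zeta=1+\frac{u'(\zeta-1)}{1+a'(\zeta-1)}\le\zeta .
\end{equation}
A gate with disagreeing inputs multiplies the expectation by $\lambda(\zeta)=(\zeta^2+4)/5\zeta\le1$. Note that $\lambda(\zeta)=\lambda(4/\zeta)$. Using $3a'+u'\le1$, induction on $j$ gives
\begin{equation}\label{crude}
\E\,\zeta^{|X_j|}\le\big(1+(\zeta-1)/3\big)^n .
\end{equation}
For $j=1$ this is the inequality $(\zeta-1)(\zeta-4)\le0$.

In the last layers we also use the randomness of the matchings. For $1\le z\le2$, put
$$
\psi_z(m)=z^m+(z/2)^n(4/z)^m=2^m\big((z/2)^m+(z/2)^{n-m}\big),
$$
and let $m_*=\min(m,n-m)$. Expose, one after another, the partners of $\lceil m_*/2\rceil$ still unmatched wires of the minority type. Each partner has the opposite type with conditional probability at least $1/4$. Hence a gate step turns $\psi_z(m)$ into at most
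$$
\psi_z(m)\,e^{-(1-\lambda(z))m_*/8}\le2\cdot2^m\Big(\frac z2\,e^{-(z-1)/40}\Big)^{m_*}\le2\psi_{z'}(m),\qquad z'-1=\tfrac{79}{80}(z-1).
$$
Here we used $1-\lambda(z)=(z-1)(4-z)/5z\ge(z-1)/5$. By \eqref{noise}, a noise step multiplies $\psi_z$ by at most $e^{2t^2n}$.

Start from $2^m\le\psi_2(m)$ and go back $\tau<L$ layers. By \eqref{crude} with $\zeta=4$, we have $\E\psi_z(|X_{L-\tau}|)\le2z^n$. Therefore
$$
\E\,2^{|X_L|}\le2^{\tau+1}\exp\big(2t^2\tau n+(79/80)^\tau n\big).
$$
Take $\tau=\lceil C_1\log(2/\gamma)\rceil$, with $C_1$ so large that $(79/80)^\tau\le\theta\gamma/36$. Since $t\le3\gamma$, we have $t^2\log(2/\gamma)\le3\gamma\,t\log(6/t)$. So $2t^2\tau\le\theta\gamma/36$ if $t_0$ is small. Finally, if $C$ is large, then $\tau<L$ and $2^{\tau+1}\le e^{\theta\gamma n/36}$. Together with \eqref{tilt} and Lemma \ref{l:second}, this proves the theorem. \qed

\subsection{Decay estimates}

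\begin{prop}\label{p:weights}
There are absolute constants $d$ and $\kappa>0$ with the following property. For every $\delta>0$ there are $\eta,t_0,L_0>0$ such that, if $t\le t_0$, $L\ge L_0$ and the architecture is $(\eta,K)$-sparse, then for every gate $j$
\begin{equation}\label{W}
\sum_{P\ni j,\ |P|\le K}\|w(P)\|^s\,e^{\kappa|P|}\le\delta .
\end{equation}
\end{prop}

\begin{proof}
Put $y=2(3/5)^d$. Choose first $d$, and then $\kappa\le1/4D$, so that
\begin{equation}\label{choice}
e^{4\kappa}\big(2\cdot5^{-s/2}+6y^{s/4}\big)<1 .
\end{equation}
Below, $C_d$ denotes constants that depend only on $d$.

{\it Step 1: skeletons.} Let $H$ be a connected history with $P=\ov H$ and $|P|\le K$. A {\it source} is an active gate, outside the first layer, at which no wire of $H$ ends. The wires of $H$ from the bottom to the middle zone are {\it entries}, and those from the middle to the top zone are {\it exits}. The {\it cone} of an entry or exit is the closure of its endpoint outside the middle zone.

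The {\it pieces} of $H$ are of two kinds. The first are the sources in the top zone. The second are the {\it strands}, that is, the components into which the wires of $H$ connect the active middle gates, each taken with all wires of $H$ incident to it. The closure $\ov o$ of a strand $o$ consists of its gates and the cones of its entries and exits.

By following $H$ backward in the top zone and forward in the bottom zone, one sees that $P$ is the union of the closures of the pieces. Since $H$ is connected, the pieces form a connected family when two are joined whenever their closures meet. We call this family the {\it skeleton} of $H$. Let $N$ be its number of pieces, and $\Omega$ the sum of $\omega$ over all histories with this skeleton. By Lemma \ref{l:second} and subadditivity of $x\mapsto x^{s/2}$,
\begin{equation}\label{skel}
\|w(P)\|^s\le\sum_{\text{skeletons with closure }P}\Omega^{s/2}.
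\end{equation}

{\it Step 2: overlapping cones.} Call a wire {\it supplied} if it is an entry, an exit, or joins two gates of $P$ in the same outer zone. A {\it junction} is a top gate of $P$ with two supplied incoming wires, or a bottom gate of $P$ with two supplied outgoing wires.

Form a graph on $P$ from the wires of the strands and the supplied wires, and at each junction delete one of these two wires. Every gate remains connected to a piece, so at most $N$ components remain. Counting edges gives
\begin{equation}\label{junc}
\#\{\text{junctions}\}+\sum_{\text{strands}}\cyc(o)\le\cyc(P)+N,
\end{equation}
where $\cyc(o)$ counts only wires of $H$. Call an entry or exit {\it clean} if its cone contains no junction and no top source. A clean cone is a binary tree, and is disjoint from the other cones and from the closures of the top sources. Every gate lies in at most $D$ cones. So at most $D(\cyc(P)+2N)$ entries and exits are not clean.

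{\it Step 3: the weight of a skeleton.} The quantity $\Omega$ is a product of three factors, one for each zone.

Let $A$ be the set of entries, and $\varrho$ the state after $d$ layers. As in Lemma \ref{l:second}, the bottom factor is $\sum_Q\E(\Tr Q\varrho)^2$, summed over Pauli strings with support $A$. It is therefore at most $3^{|A|}$. It also factorizes over disjoint unions of cones. A clean cone contributes $y_d$, where
$$
y_1=\tfrac35,\qquad y_{l+1}=\tfrac15(c_0+2c_1y_l+c_2y_l^2)\le\tfrac35y_l+t^2 .
$$
For small $t$ we get $y_d\le y$. Each of the other entries costs at most $3$.

In the top zone, bound $c(g)$ by $3t^2$ at sources and by $1+t^2$ elsewhere. The numbers $\pi(g)$ are the probabilities of the three possible choices of outgoing wires. What remains is thus at most the expectation of $3^{-\#\{\text{final wires}\}}$ for a Markov evolution, in which the clean cones are independent of the rest. A clean cone contributes $y'_d$, where $y_0'=1/3$ and $y'_{l+1}=\frac25y'_l+\frac35y_l'^2\le\frac35y_l'$. So $y_d'\le y$, and the rest contributes at most one.

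Now consider a strand $o$ with $\sigma$ sources and with $\ell$ entries and exits. Call a gate {\it regular} if exactly one wire of $H$ enters it and exactly one leaves it. Let $o$ have $n_1$ regular gates and $n_2$ others. Its middle factor is at most $(1+t^2)^{|o|}5^{-n_1}(3t^2)^\sigma$. Counting all wires of $H$, we have $\sum_{g\in o}(\deg g-2)=\ell+2\cyc(o)-2$. Sources have degree at least one, and the other irregular gates have degree at least three. Hence $n_2\le\ell+2\sigma+2\cyc(o)$. If $3t\le y^2$, it follows that
$$
5^{-n_1}(3t^2)^\sigma y^\ell\le y^{-\cyc(o)}\,\mu(o),\qquad\mu(o):=5^{-n_1}\,y^{n_2/2}\,y^{\ell/2}\,t^\sigma .
$$
For a top source put $\mu(o)=t$. Combining these bounds with Step 2, we find
$$
\Omega\le(1+t^2)^{|P|}\,C_d^{\cyc(P)+N}\prod_o\mu(o).
$$
By sparsity, $\cyc(P)\le\eta|P|+r_0$. Also $|P|\le\sum_o|\ov o|$. So for small $t$ and $\eta$,
\begin{equation}\label{prod}
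\Omega^{s/2}e^{\kappa|P|}\le C_d^{r_0}\prod_o\chi(o),\qquad\chi(o):=C_d\,\mu(o)^{s/2}e^{2\kappa|\ov o|}.
\end{equation}

{\it Step 4: summation.} We claim that
$$
\delta':=\sup_j\sum_{o:\,\ov o\ni j}\chi(o)\,e^{\kappa|\ov o|}
$$
tends to zero as $t\to0$ and $L\to\infty$, uniformly in the architecture. The top sources contribute at most $C_dt^{s/2}$.

A strand with $j\in\ov o$ contains one of at most $D$ given gates. Explore it from that gate, and record at each gate which of its wires are in $H$. At each gate after the first, the wire of arrival is known. This leaves two regular records and at most six others. Moreover $|\ov o|\le|o|+D\ell$ and $y^{s/4}e^{4\kappa D}\le1$. By \eqref{choice}, the sum of $t^{-s\sigma/2}\mu(o)^{s/2}e^{4\kappa|\ov o|}$ over these strands is at most $C_d$. A strand either contains a source or crosses the whole middle zone, in which case $|o|\ge L-2d$. Hence
$$
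\delta'\le C_d\big(t^{s/2}+e^{-\kappa(L-2d)}\big),
$$
which proves the claim.

Assume $\delta'\le\kappa$. Let $\Xi_l$ be the supremum over $j$ of the sum of $\prod\chi(o)$ over connected families that have a spanning tree of height at most $l$, rooted at a piece whose closure contains $j$. Then $\Xi_0\le\delta'$ and
$$
\Xi_{l+1}\le\sup_j\sum_{o:\,\ov o\ni j}\chi(o)\,e^{|\ov o|\,\Xi_l}.
$$
By induction, $\Xi_l\le\delta'$ for all $l$. By \eqref{skel} and \eqref{prod}, the left side of \eqref{W} is at most $C_d^{r_0}\delta'$.
\end{proof}

\subsection{Bounds on the ratios}

For a set $T$ of gates, let $\E^T$ and $\P^T$ refer to the probability measure with density $Z_T$. Write $\E^0=\E^{\{g_0\}}$. We have $\E^0\rho(T)=1$ for every $T$. However, \eqref{Q} contains the square of $\rho$, and so we need a moment of order $2s>1$.

Let $\Delta$ be defined by
$$
\Delta^2=\sum_{H:\,|\ov H|>K/2}\omega(H).
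$$
By Lemma \ref{l:second}, any sum of distinct $f_H$ with $|\ov H|>K/2$ has $L^1$ norm at most $\Delta$.

\begin{prop}\label{p:ratio}
There are $\delta,\eta\in(0,1)$ and $A,m_0>0$, depending only on $b$, with the following property. Suppose that the architecture is $(\eta,K)$-sparse and that \eqref{W} holds. Let $\Lambda\ni g_0$ be a connected set of $m$ gates, with $m_0\le m\le K/2$ and $\Delta\le e^{-Am}$. Let each of $w_1,w_2$ be a product of weights of disjoint polymers contained in $\Lambda$. Then, for every $T\subset\Lambda$,
$$
\E^0\big(|w_1w_2|\,\rho(T)^2\big)^s\le e^{\kappa m/4}\big(\|w_1\|\,\|w_2\|\big)^s .
$$
\end{prop}

\begin{proof}
Put $\phi(T)=Z_T/Z_\Lambda$. The left side equals
\begin{equation}\label{goal}
\E^\Lambda\big[\,|w_1w_2|^s\,\phi(T)^{2s}\,\phi(\{g_0\})^{-\alpha}\big].
\end{equation}
Under $\P^\Lambda$, the gates in $\Lambda^+$ are Haar distributed, and independent of each other and of the rest. Let $h\in(0,1)$ be a small constant, fixed in Step 3. Choose $\xi>0$ with $(4/h)^\xi\le e^h$, and put $r=\lceil1/h\rceil$. Constants $C_d$ do not depend on $h$.

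{\it Step 1: interpolation by polynomials of low degree.} Fix a rooted spanning tree of $\Lambda$. Repeatedly select a lowest vertex whose subtree has more than $r$ vertices, and cut that subtree off. Let $\Gamma$ consist of the selected vertices and $g_0$. Then $|\Gamma|\le hm+1\le2hm$, and removing $\Gamma$ from the tree leaves components of size at most $r$.

For $\Gamma\subset T\subset\Lambda$ and $z\in[0,1]$, let $G_T(z)$ be the average of $\phi(T\cup J)$, where $J$ contains each gate of $\Lambda\setminus T$ independently with probability $1-z$. Then $G_T(0)=1$ and $G_T(1)=\phi(T)$. Moreover,
\begin{equation}\label{GT}
G_T(z)=\sum_\cP z^{\deg\cP}\,w(\cP)\,\frac{Z_{\Lambda\cup\cP}}{Z_\Lambda}.
\end{equation}
The sum is over families of disjoint polymers that meet $\Lambda$ and avoid $T$. We identify such a family with its union, and write $\deg\cP=|\cP\cap\Lambda|$. Call $\cP$ {\it small} if it covers at most $K/2$ gates.

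Let $\Pi_T$ be the part of \eqref{GT} that comes from small families with $\deg\cP\le\xi m$. Let $\Theta$ be the supremum of $|G_T(z)-\Pi_T(z)|$ over $T$ and $z\in[0,1]$. We claim that, for any prescribed $A'$, the constants $\delta,\eta,A,m_0$ can be chosen so that
\begin{equation}\label{Theta}
\P^\Lambda(\Theta>e^{-m})\le e^{-A'm}.
\end{equation}

Suppose that a polymer $P$ avoids $\Gamma$ and meets $l$ of the components. Since $P$ is connected, it contains at least $|P\setminus\Lambda|+l-1$ wires that are not in the spanning tree. So adding $P$ creates at least $l-1$ independent cycles. For a small family of $N$ polymers, sparsity therefore gives
$$
\deg\cP\le r\big(N+\cyc(\Lambda\cup\cP)\big)\le r\Big(N+\eta m+\eta\sum_{P\in\cP}|P|+r_0\Big).
$$
The function $Z_{\Lambda\cup\cP}$ has mean one and does not depend on the gates in $\cP$. Hence
$$
\E^\Lambda\big[\,|w(\cP)|\,Z_{\Lambda\cup\cP}/Z_\Lambda\big]=\E|w(\cP)|\le\prod_{P\in\cP}\|w(P)\| .
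$$
Let $Y>1$, and take $\eta$ and $\delta$ so small that $Y^{r\eta}\le e^\kappa$ and $\delta Y^r\le1$. By \eqref{W}, $\|w(P)\|\le\|w(P)\|^s\le1$ for $|P|\le K$. Insert the factor $Y^{\deg\cP-\xi m}$, and assign to each polymer one of its gates in $\Lambda$. The small families that avoid $\Gamma$ and have degree above $\xi m$ then contribute to $\E^\Lambda\Theta$ at most
$$
Y^{-\xi m}\,Y^{r(\eta m+r_0)}(1+\delta Y^r)^m\le Y^{rr_0}\big(2e^\kappa Y^{-\xi}\big)^m .
$$
For fixed $T$ and fixed degree, the families that are not small add up to $Z_\Lambda^{-1}$ times a sum of distinct $f_H$ with $|\ov H|>K/2$. They contribute at most $2^m(m+1)\Delta$ in total. Choose $Y$, then $\eta$ and $\delta$, and then $A$ and $m_0$. Markov's inequality gives \eqref{Theta}.

{\it Step 2: consequences of $\Theta\le e^{-m}$.} We use Chebyshev's inequality for polynomials: if a polynomial of degree at most $\xi m$ is bounded by one on a subinterval of $[0,1]$ of length $h$, then it is bounded by $(4/h)^{\xi m}\le e^{hm}$ on $[0,1]$.

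By Lemma \ref{l:unif}, $0\le G_T\le(1+16^Dh)^m$ on $[0,h]$. Applying the inequality to $\Pi_T$, we get $\phi(T)\le3e^{C_dhm}$ whenever $T\supset\Gamma$. For the other sets, $\phi(T)\le16^{D|\Gamma|}\phi(T\cup\Gamma)$. Thus
\begin{equation}\label{up}
\phi(T)\le3e^{C_dhm}\qquad\text{for all }T\subset\Lambda .
\end{equation}

Next, $\Pi_\Gamma(0)\ge3/4$. So there is $z\in[1-h,1]$ with $|\Pi_\Gamma(z)|\ge\frac34e^{-hm}$. For $m\ge m_0$ it follows that
$$
\tfrac12e^{-hm}\le G_\Gamma(z)\le\sum_{J\subset\Lambda\setminus\Gamma}h^{|J|}\phi(\Gamma\cup J).
$$
Since $\sum_Jh^{|J|/2}\le e^{\sqrt h\,m}$, some $J$ satisfies $\phi(\Gamma\cup J)\ge\frac12e^{-2\sqrt h\,m}h^{-|J|/2}$. Therefore
\begin{equation}\label{low}
\phi(\{g_0\})^{-\alpha}\le2e^{2\sqrt h\,m}\sum_{J\subset\Lambda\setminus\Gamma}h^{\alpha|J|/2}\big(Z_{\{g_0\}}/Z_{\Gamma\cup J}\big)^{-\alpha}.
\end{equation}

{\it Step 3: conclusion.} Fix $J$ and put $I=(\Gamma\cup J)^+\setminus\{g_0\}^+$, a subset of $\Lambda^+$. By Lemma \ref{l:unif}, we may replace $|w_1|$ and $|w_2|$ by their $L^2$ norms over the gates in $I$, at the cost of $16^{|I|}$ each. We then integrate over $I$ by Lemma \ref{l:neg}, and over the remaining gates by H\"older's inequality. This gives
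$$
\E^\Lambda\big[\,|w_1w_2|^s\big(Z_{\{g_0\}}/Z_{\Gamma\cup J}\big)^{-\alpha}\big]\le C_d^{|\Gamma|+|J|}\big(\|w_1\|\,\|w_2\|\big)^s .
$$
We have $\sum_J(C_dh^{\alpha/2})^{|J|}\le(1+C_dh^{\alpha/2})^m$ and $\alpha/2>1/3$. So by \eqref{up} and \eqref{low}, the event $\Theta\le e^{-m}$ contributes to \eqref{goal} at most
$$
18\exp(C_dh^{1/3}m)\big(\|w_1\|\,\|w_2\|\big)^s .
$$
Fix $h$ with $C_dh^{1/3}\le\kappa/8$.

On the complementary event we use the bounds $|w_1w_2|\le16^{2m}\|w_1\|\|w_2\|$ and $\phi(T)\le16^{Dm}$ from Lemma \ref{l:unif}. By Lemma \ref{l:neg}, H\"older's inequality and \eqref{Theta}, this event contributes at most
$$
C_d^m\,e^{-(1-\alpha/\alpha')A'm}\big(\|w_1\|\,\|w_2\|\big)^s .
$$
Taking $A'$ and $m_0$ large completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}

We choose the constants in the following order. Take $d$ and $\kappa$ from Proposition \ref{p:weights}, and $\delta,\eta,A,m_0$ from Proposition \ref{p:ratio}. Decrease $\delta$ so that $e^{-\kappa/2}+\delta\le1$. Decrease $\eta$, and choose $t_0$ and $L_0$, so that Proposition \ref{p:weights} applies. Take $\theta$ from Lemma \ref{l:sparse} and put $K=\theta n$.

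If $|\ov H|>K/2$, then $|S(H)|\ge\theta n/2D$. Apply Theorem \ref{t1} with $\theta/2D$, decreasing $t_0$ once more, and then Markov's inequality. For $C$ large in \eqref{hyp}, all architectures outside a set of probability $n^{-b}$ are $(\eta,K)$-sparse, satisfy \eqref{W}, and have
$$
\Delta\le e^{-c\gamma n},\qquad c=\theta/96D .
$$
Fix such an architecture.

We use the tree of Section \ref{s:ls} with $k=\lceil A_1\log(n/\varepsilon)\rceil\ge m_0$, $k'=A_2k$ and $\beta=e^{\kappa k'}$. The constants $A_1,A_2$ are chosen below and do not depend on $C$. Since $\gamma n\ge C\log(n/\varepsilon)$, a large $C$ ensures that
$$
k+k'\le K/2,\qquad\Delta\le e^{-(A+\kappa)(k+k')} .
$$

{\it Terminal nodes.} To each node attach the number
$$
\Phi_\nu=\big(\|w_1\|\,\|w_2\|\big)^s\exp\Big(\frac\kappa2|T_1\cup T_2|+\frac\kappa2|T_1\triangle T_2|\Big).
$$
The child that adds only $j$ has $e^{-\kappa/2}$ times the value of its parent. By independence of disjoint polymers, the child that adds $P$ has at most $\|w(P)\|^se^{\kappa|P|}$ times that value. By \eqref{W}, the values of the children add up to at most the value of the parent. So the values of the terminal nodes add up to at most $e^\kappa$. Let $\cQ_1$ be the first sum in $\cQ(\rho)$. Proposition \ref{p:ratio} with $\Lambda=T_1\cup T_2$ gives
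$$
\E^0\cQ_1^s\le2\sum_{\rm terminal}\Phi_\nu\,e^{-\kappa|T_1\cup T_2|/4}\le2e^\kappa e^{-\kappa k/4}.
$$

{\it Internal nodes.} By \eqref{rec}, $Z_{\{g_0\}}e_\rho(T,j)$ is the sum of $w(P)Z_{T\cup P}$ over the polymers $P\ni j$ that avoid $T$ and have $|P|>k'$. We treat $|P|\le K$ by \eqref{W} and the rest by the definition of $\Delta$. This gives
$$
\E^0|e_\rho(T,j)|\le e^{-\kappa k'}+\Delta\le2/\beta .
$$
There are $e^{O(k)}$ internal nodes, and at each of them $|w_\nu|\le16^{2k}$ by Lemma \ref{l:unif}. Also $\E^0\rho(T)=1$. So the second sum $\cQ_2$ in $\cQ(\rho)$ satisfies
$$
\E^0\cQ_2^{1/2}\le e^{O(k)}\beta^{-1/2}\le e^{-k},
$$
once $A_2$ is large.

Let $v$ be the minimizer of Proposition \ref{p:ls}. Let $\hat\rho$ be the point nearest to $v(\emptyset)$ in $[0,16^D]$, an interval that contains $\rho(\emptyset)$. For $A_1$ large,
\begin{equation}\label{err}
\E^0|\hat\rho-\rho(\emptyset)|\le16^D\,\E^0\min\big(1,\cQ(\rho)\big)\le16^D\big(\E^0\cQ_1^s+\E^0\cQ_2^{1/2}\big)\le\varepsilon/n .
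\end{equation}
The time needed to compute $\hat\rho$ is $e^{O(k)}=(n/\varepsilon)^{O(1)}$.

It remains to pass from the zero outcome to a general $x=(x_1,\dots,x_i)$. We follow the gates of the last layer by the bit flips that take $x$ to zero. This does not change their law. Write $\rho_x$, $\hat\rho_x$ and $Z_x$ for the resulting values of $\rho(\emptyset)$, $\hat\rho$ and $Z_{\{g_0\}}$. Then $p(x)=4^{-i}Z_x\rho_x$, and $Z_x$ does not depend on $x_i$.

Let $q_i(x_i|x_{<i})$ be proportional to $\hat\rho_x$, and uniform if all four values vanish. Then
$$
\big\|p(\cdot\,|x_{<i})-q_i(\cdot\,|x_{<i})\big\|_\TV\le\frac{\sum_{x_i}|\rho_x-\hat\rho_x|}{\sum_{x_i}\rho_x}.
$$
Multiply by $p(x_{<i})=4^{-i}Z_x\sum_{x_i}\rho_x$, sum over $x_{<i}$, and take expectations. The result is at most the left side of \eqref{err}. \qed

\section{From conditional probabilities to samples}\label{s:sample}

\noindent{\bf Proof of Theorem \ref{t3}.} Draw $x_1,\dots,x_{n/2}$ in turn from the distributions $q_i$. Couple this procedure with sequential sampling from $p$, optimally at each step for as long as the two agree. The probability that they ever disagree is at most
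$$
\sum_i\sum_{x_{<i}}p(x_{<i})\,\big\|p(\cdot\,|x_{<i})-q_i(\cdot\,|x_{<i})\big\|_\TV .
$$
By Theorem \ref{t2}, its expectation is at most $\varepsilon$.

Now let the noise act after the last layer as well. Each qubit is then measured with the effects $\cN^*(|0\rangle\langle0|)$ and $\cN^*(|1\rangle\langle1|)$. They add up to the identity, so they are diagonal in a common basis. The measurement is therefore a fixed one-qubit unitary, followed by a measurement in the computational basis and a classical channel on the resulting bit. We absorb the unitaries into the last layer of gates, which remain Haar distributed, and apply the classical channel to each bit of the sample. This does not increase the total variation distance. \qed

\section{Amplitude damping and depolarizing noise}\label{s:ex}

We close with the noise model of \cite{FGGKS}. Let $\cN$ be depolarizing noise of strength $\lambda_1$, followed by amplitude damping of strength $\lambda_2$, with $\lambda=\max(\lambda_1,\lambda_2)>0$. Then
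$$
t=\lambda_2,\qquad\gamma=1-(1-\lambda_1)^2(1-\lambda_2)(1-\lambda_2/3)\ge\lambda .
$$
Theorem \ref{t3} with $b=1$ gives the following statement.

\begin{thm}
There are absolute constants $t_0,C>0$ with the following property. Suppose that $\lambda_2\le t_0$, $L\ge C\log(2/\lambda)$ and $\lambda n\ge C\log(n/\varepsilon)$. Then the all-to-all random circuit with this noise can be sampled classically in time $(n/\varepsilon)^C$, with total variation error at most $\varepsilon+1/n$ on average over the architecture and the gates.
\end{thm}

\noindent{\it Remark.} 5. The case $\lambda_1=0$ is pure amplitude damping, for which no depolarizing component is needed. The case $\lambda_2=0$ is the noise model of \cite{AGLLV}. For all-to-all circuits the depth threshold drops from order $\log n$ to order $\log(2/\lambda)$, and the exponent from $O(1/\lambda)$ to a constant.

\begin{thebibliography}{99}
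\bibitem{AGLLV} D. Aharonov, X. Gao, Z. Landau, Y. Liu, U. Vazirani, A polynomial-time classical algorithm for noisy random circuit sampling, STOC 2023, arXiv:2211.03999.
\bibitem{AM} M. Aizenman, S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, Comm. Math. Phys. 157 (1993).
\bibitem{BGH} M. Ben-Or, D. Gottesman, A. Hassidim, Quantum refrigerator, arXiv:1301.1995.
\bibitem{BM} J. van den Berg, C. Maes, Disagreement percolation in the study of Markov fields, Ann. Probab. 22 (1994).
\bibit!em
\end{thebibliography}
\end{document}
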